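# Weight at small overlap and peaked samples in the one-dimensional long-range Ising spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-field Ising spin glass on a ring with Gaussian couplings of variance $r^{-2\sigma}$. For $1/2<\sigma\le 2/3$ and every temperature, we prove that each neighborhood of zero overlap keeps a positive weight in the thermodynamic limit. The median cumulative overlap distribution stays positive, and the fraction of peaked samples $\Delta(q_0,\kappa)$ tends to one for all $q_0$ and $\kappa$. For each fixed $q_0$, the same statements hold on an interval of $\sigma$ that extends past the mean-field boundary $2/3$. In the ordered phase these are the predictions of replica symmetry breaking, and they exclude the droplet picture. No perturbation is added to the Hamiltonian.

## I. INTRODUCTION

The two main descriptions of the spin-glass state disagree about small overlaps. With replica symmetry breaking (RSB) [1], two equilibrium configurations are nearly orthogonal with a probability that survives as the system grows. In the droplet picture [2] this probability vanishes in the ordered phase.

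Wittmann *et al.* [3] tested the two pictures using the fraction of peaked samples $\Delta$ of Yucesoy, Katzgraber and Machta [4] and the median cumulative distribution of Middleton [5]. They simulated short-range models and diluted long-range rings with $\sigma=0.6$, $0.784$ and $0.896$. The accessible sizes gave an unambiguous answer only for the Sherrington-Kirkpatrick (SK) model.

For SK, zero belongs to the support of the Parisi measure [6], and Aronow and Lopatto [7] have identified the limiting overlaps with that measure. For the long-range ring [8], Franz [9] proved low-temperature order for $1/2<\sigma<1$. Franz, Parisi and Ricci-Tersenghi [10] proved that the modulus of the overlap fluctuates at sufficiently low temperature in that whole range. These two theorems do not locate the overlap distribution. They allow a gap around zero, in which case the small-overlap tests of Ref. [3] would show no RSB.

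Here we exclude this gap for $\sigma\le2/3$ at every temperature, and determine the limit of $\Delta$. If the gap existed, replacing bonds by fields at a length $\ell$ would have a definite free-energy cost. Optimizing the fields at a larger length shows that the cost is smaller than that. The two-length comparison comes from Ref. [9], where it is applied to a single trial overlap. We apply it to the full Parisi function. This requires separating fluctuations at the bottom of the tree of states from those higher up.

Section II defines the model and Sec. III develops the tools. Section IV defines the observables, Sec. V states and proves the theorem, and Sec. VI discusses its scope.

## II. MODEL

The Hamiltonian of $N$ Ising spins on a ring is
$$\mathcal H=-\sum_{i<j}J_{ij}S_iS_j .$$
The $J_{ij}$ are independent centered Gaussians of variance $r_{ij}^{-2\sigma}$, with $1/2<\sigma<1$. The distance $r_{ij}$ may be the chord distance of Ref. [3] or the arc distance of Refs. [9,10]. All bonds are present, whereas Ref. [3] simulates a diluted version.

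Put $\beta=1/T$, $\alpha=2\sigma-1$ and $V_j=\beta^2j^{1-\alpha}$. Unless stated otherwise, constants $C,c>0$ depend only on $\sigma$, uniformly on compact subsets of $(1/2,1)$. The symbol $\asymp$ denotes equality up to such constants.

Let $v(d)$ be the variance of $\beta J_{ij}$ at arc distance $d\le D=\lfloor N/2\rfloor$. It is convex and decreasing. A *window* $B$ is an arc or the whole ring. As in Ref. [9], give the windows the following weights $c_B\ge0$:

- $v(j-1)-2v(j)+v(j+1)$ for an arc of length $2\le j<D$;
- $v(D-1)-v(D)$ for an arc of length $D$;
- $v(D)$ for the whole ring.

Telescoping shows that the variance of a bond is the sum of $c_B$ over the windows containing its two ends. The loads $w_j=N^{-1}\sum_{|B|=j}c_B|B|^2$ satisfy
$$\sum_{J\le j<2J}w_j\le C\beta^2J^{-\alpha},\qquad \sum_{j>J}w_j\ge c\beta^2J^{-\alpha}\quad(J\le D).\tag{1}$$
For large $J$ the first bound follows by inserting $d=\lfloor J/2\rfloor$ in the decomposition. The second follows by inserting $d=J$.

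For two configurations we write $\tau_i=S_iS_i'$ and $R_B=|B|^{-1}\sum_{i\in B}\tau_i$. The overlap of the whole ring is $R$.

## III. METHODS

### A. Free energy with a cascade of fields

Fix an integer $k$ and put $x_l=l/k$. A *path* is a nonnegative, nondecreasing function on $[0,1)$ that is constant on each $[x_l,x_{l+1})$. Points of this interval are at *level* $l$. The $L^2[0,1]$ norm is written $\|\cdot\|$.

Allow arbitrary variances $v_{ij}$ for $\beta J_{ij}$, and give each site a path $p_i$. Add a field $h_i=g_{i,0}+\dots+g_{i,k-1}$ with independent centered Gaussian increments, whose sum up to level $l$ has variance $p_i(x_l)$. For $z=(v,p)$ define
$$\Phi_{k-1}=\ln\sum_Se^{-\beta\mathcal H+h\cdot S},\qquad \Phi_{l-1}=x_l^{-1}\ln \mathbb E_{g_l}e^{x_l\Phi_l},$$
$$\psi(z)=\frac1N\Big[\mathbb E\Phi_0-\tfrac12\sum_{i<j}v_{ij}-\tfrac12\sum_ip_i(x_{k-1})\Big].$$
Each $\Phi_l$ is jointly convex in the bonds and fields. We write $F$ for $\psi$ in the original model, without fields.

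Sample the bonds and $g_0$ from their Gaussian laws. Then sample each $g_l$ with relative density $e^{x_l(\Phi_l-\Phi_{l-1})}$, and finally sample $S$ from the Gibbs measure. Let $\mathcal F_l$ be generated by the bonds and $g_0,\dots,g_l$. For $x$ at level $l$, let $\mathbb E_x$ average over two copies that share $\mathcal F_l$ and continue independently. Gaussian integration by parts gives
$$d\psi=-\frac1{2N}\int_0^1\mathbb E_x\Big[\sum_{i<j}\tau_i\tau_j\,dv_{ij}+\sum_i\tau_i\,dp_i(x)\Big]dx.\tag{2}$$

Let $m_l=\nabla_h\Phi_l$ and $\Omega_l$ be the conditional mean and covariance of $S$ given $\mathcal F_l$. Put $H_l=\nabla_h^2\Phi_l$ and $\Gamma(x)=N^{-1}\mathbb E|m_l|^2$. Since $m_l$ is a martingale, $\Gamma$ is a path. We have $H_{k-1}=\Omega_{k-1}$ and
$$H_{l-1}=\mathbb E[H_l|\mathcal F_{l-1}]+x_l\operatorname{Cov}(m_l|\mathcal F_{l-1}).$$
Induction gives
$$0<x_{l+1}\Omega_l\le H_l\le\Omega_l,\qquad \operatorname{tr}\Omega_l\le N.\tag{3}$$

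Suppose that $g_{l+1}$ has variance $a$ at every site. Given $\mathcal F_l$, its covariance matrix is $a(1+x_{l+1}aH_l)$, and its cross-covariance with $m_{l+1}$ is $aH_l$. The Cauchy-Schwarz inequality therefore yields
$$\Gamma(x_{l+1})-\Gamma(x_l)\ge \frac aN\,\mathbb E\operatorname{tr}\big[H_l^2(1+x_{l+1}aH_l)^{-1}\big].\tag{4}$$

The next lemma is due to Pei for quenched disorder; see Lemma 6 of Ref. [9], which also treats one tilted level, and Ref. [11]. The same argument covers a cascade.

**Lemma 1.** *The function $\psi$ is jointly concave in $(v,p)$.*

*Proof.* Write the exponent as $\sum_\nu b_\nu\omega_\nu S_\nu$, where the $\omega_\nu$ are standard Gaussians and the $S_\nu$ are spin products. Vary the amplitudes $b$ in a direction $d$, and put $L=\sum d_\nu\omega_\nu S_\nu$. Differentiating the recursion twice gives
$$(\mathbb E\Phi_0)''=\tfrac12\int\mathbb E_x(L-L')^2dx.$$

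Condition a pair at level $l$ on $S$ and $S'$. The density of its Gaussian variables, relative to the standard one, is the exponential of a linear function minus a combination of the $\Phi_j$. The coefficients are $2x_{l+1}-x_l$ for $\Phi_l$ and $1/k$ for the others. All are nonnegative, so the Brascamp-Lieb inequality [12] bounds conditional variances by squared gradients.

Multiply each $\omega_\nu$ by $S_\nu S'_\nu$ and exchange the two continuations. This preserves the conditional density and reverses the sign of $L-L'$. Its conditional mean is therefore zero, and
$$(\mathbb E\Phi_0)''\le\sum_\nu d_\nu^2e_\nu,\qquad e_\nu=1-\int_{x_\nu}^1\mathbb E_xS_\nu S'_\nu\,dx.$$
Here $x_\nu$ is the level of the variable, and is zero for a bond.

Integration by parts gives $\partial_{b_\nu}\mathbb E\Phi_0=b_\nu e_\nu$. The Hessian in the amplitudes is thus $\operatorname{diag}(e)+4\operatorname{diag}(b)\,\mathsf H\operatorname{diag}(b)$, where $\mathsf H$ is the Hessian in the variances. Hence $\mathsf H\le0$. Zero variances follow by continuity. ∎

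### B. Replacing bonds by fields

Take a family of weighted windows present in $z$, and a trial path $u$. For each window, subtract $c_B$ from the variance of every bond in $B$, and add $c_B|B|u$ to the path of every site in $B$. Call the result $z[u]$, and define
$$\mathcal P(u)=\psi(z[u])+\frac1{4N}\sum_Bc_B\big(|B|^2\|u\|^2+|B|\big),$$
$$\mathcal D_z(u)=\frac1{4N}\sum_Bc_B|B|^2\int\mathbb E_{z,x}\big(R_B-u(x)\big)^2dx .$$
By Eq. (2), $\mathcal D$ is the derivative along the linear interpolation from $\psi(z)$ to $\mathcal P(u)$. This is Guerra's interpolation [13]. Concavity gives
$$0\le\mathcal D_{z[u]}(u)\le\mathcal P(u)-\psi(z)\le\mathcal D_z(u).\tag{5}$$

Let $\lambda_i=\sum_{B\ni i}c_B|B|$, and let $\bar\lambda$ be its site average. Let $\bar\Gamma$ be the $\lambda_i$-weighted average of $\mathbb E m_{l,i}^2$ at $z[u]$. The tangent inequality at $z[u]$ gives
$$\mathcal P(u')\le\mathcal P(u)+\tfrac14\bar\lambda\big(\|u'-\bar\Gamma\|^2-\|u-\bar\Gamma\|^2\big).\tag{6}$$
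The upper bounds in Eqs. (5) and (6) are linear in the displacement of $z$. They therefore add when several changes are made at once.

### C. Fluctuations of a window overlap

In this subsection $z$ is translation invariant. For a window $B$ put
$$W(x)=\mathbb E_x\big(R_B-\Gamma(x)\big)^2,\qquad \chi_l=|B|^{-2}\sum_{i,j\in B}\mathbb E(H_l)_{ij}^2.$$
Set $\Gamma(x)=1$ for $x\ge1$ and $\chi_l=0$ for $l\ge k$. The averaging over levels in the next proof is adapted from Aronow and Lopatto [14] and Franz [9].

**Lemma 2.** *Let $x$ be at level $l$, let $0<t\le x/2$, and put $n=\lceil kt\rceil$. Let $\tilde\chi$ be $\chi_l$ plus the mean of $\chi_j$ over $|j-l|<n$. Then*
$$W(x)\le C\Big[\frac{\tilde\chi}{xt}+\big(\Gamma(x+t)-\Gamma(x-t)\big)^2\Big].\tag{7}$$
*Moreover, for $x\le x'<1$,*
$$W(x)\le W(x')+2\big[\Gamma(x')-\Gamma(x)\big].\tag{8}$$

*Proof.* Scalar products of spin vectors are restricted to $B$ and divided by $|B|$. Put $Y_j=S\cdot m_j-|m_j|^2/2$, with $m_j=S$ for $j\ge k$. Let $\bar Y_+$ and $\bar Y_-$ be its means over the $n$ levels beginning and ending at $l$, respectively.

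Given $S$, the negative log density of the Gaussian variables $\omega$ has Hessian $1+k^{-1}\sum_j\nabla_\omega^2\Phi_j$. By gauge invariance, the conditional law of $\bar Y_\pm$ does not depend on $S$. Joint convexity of $\Phi_j$ in $\omega$ and $h$ gives, for any vector $a$,
$$(a\cdot\nabla_\omega Y_j)^2\le\big(a^{\mathsf T}\nabla_\omega^2\Phi_j\,a\big)\,|B|^{-2}(S-m_j)_B^{\mathsf T}H_j(S-m_j)_B .$$
Apply Cauchy-Schwarz in $j$, then Brascamp-Lieb, then Eq. (3). The result is
$$\operatorname{Var}\bar Y_\pm\le\frac k{n^2}\sum_j\frac{\chi_j}{x_{j+1}}\le\frac{C\tilde\chi}{xt}.$$

Put $A_\pm=2\mathbb E[\bar Y_\pm|\mathcal F_l]$. The martingale property gives $A_+\ge|m_l|^2$. It also shows that $|m_l|^2-A_-$ is the mean of $|m_l-m_j|^2$ over the lower group of levels. The means of $A_\pm$ lie between $\Gamma(x-t)$ and $\Gamma(x+t)$. Consequently, both $\mathbb E(|m_l|^2-\Gamma(x))^2$ and $\mathbb E(A_+-A_-)^2$ are bounded by the right side of Eq. (7).

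Write $\eta=S-m_l$, and let $\bar m$ be the mean of $m_j$ over the lower group. Then $\bar m\cdot\eta=\bar Y_--A_-/2$, so $\mathbb E(\bar m\cdot\eta)^2\le\operatorname{Var}\bar Y_-$.

Let $\varrho$ be the Hilbert-Schmidt norm of the $B\times B$ block of $\Omega_l$, divided by $|B|$. By Eq. (3), $\mathbb E\varrho^2\le\chi_l/x^2$. Also,
$$\mathbb E\big[((m_l-\bar m)\cdot\eta)^2\big|\mathcal F_l\big]\le(A_+-A_-)\varrho\le\tfrac12\big[(A_+-A_-)^2+\varrho^2\big].$$
Equation (7) now follows from the orthogonal decomposition
$$W(x)=\mathbb E\big(|m_l|^2-\Gamma(x)\big)^2+2\mathbb E(m_l\cdot\eta)^2+\mathbb E\varrho^2 .$$

Finally, $\mathbb E_xR_B^2=|B|^{-2}\sum_{i,j\in B}\mathbb E\big(\mathbb E[S_iS_j|\mathcal F_l]\big)^2$ is nondecreasing in $x$. This gives Eq. (8). ∎

We need one estimate from the literature. Let $\mathcal X_j$ be the Gaussian pair Hamiltonian whose bond variance is $j^{-2}$ times the number of the $N$ arcs of length $j$ that contain the bond. Let $G$ have independent centered Gaussian bonds with a translation-invariant law. Write $\mathsf p$ for the expected log partition function per spin. Lemma 4 of Ref. [9] states that, for independent processes and $\lambda>0$,
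$$0\le\mathsf p(G+\sqrt\lambda\,\mathcal X_N)-\mathsf p(G+\sqrt\lambda\,\mathcal X_j)\le4096\sqrt{\lambda/j}.\tag{9}$$
The overlap locking of Refs. [9,10] then extends to weak fields.

**Lemma 3.** *Add to the original model the same path at every site, with maximum $a/N$. Then*
$$\int\mathbb E_x(R_B-R)^2dx\le CV_{|B|}^{-1/2}+Ca/V_N.$$

*Proof.* Put $Q_j=\int\mathbb E_xR_B^2\,dx$ for $|B|=j$, and $j'=\min(2j,N)$. The bonds contain an independent component $\sqrt\lambda\,\mathcal X_{j'}$ with $\lambda=\beta^2j'^{-\alpha}$. Replace it by $\sqrt\lambda\,\mathcal X_j$.

By Lemma 1, $\mathbb E\Phi_0/N$ drops by at least $\lambda(Q_j-Q_{j'})/4$. By Eq. (9), it drops by at most $4096\sqrt{\lambda/j}+a/N$. Sum over successive doublings. Translation invariance identifies $Q_{|B|}-Q_N$ with the required integral. ∎

With $|B|=1$ and $a=0$ this recovers $\mathbb E\langle R^2\rangle\ge1-CT$. An ordered phase therefore exists for either choice of distance.

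## IV. MEASURED QUANTITIES

Let $P_{\mathcal J}$ be the law of $R$ for two independent replicas of one sample, and put $I_{\mathcal J}(q_0)=P_{\mathcal J}([-q_0,q_0])$. Its mean and median over samples are $I^{\rm av}(q_0)$ and $I^{\rm med}(q_0)$.

To define peaks, make a normalized histogram of $P_{\mathcal J}$ with any bin width that tends to zero as $N\to\infty$. Then $\Delta(q_0,\kappa)$ is the probability that the histogram exceeds $\kappa$ somewhere in $|q|<q_0$. For $q_0$ below the Edwards-Anderson order parameter, the droplet picture predicts that all three quantities tend to zero.

We also use the Ruelle cascade array $(\Lambda_{ab})$ with $\Lambda_{12}$ uniform on $[0,1]$ [15,16]. It is ultrametric. For $0<x<1$, the classes of the relation $\Lambda_{ab}\ge x$ have Poisson-Dirichlet weights with parameter $x$. There are infinitely many such weights, all positive.

## V. RESULTS

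**Theorem.** *For every $q_0\in(0,1)$ there is $\sigma_0>2/3$, depending only on $q_0$, with the following property. For $1/2<\sigma<\sigma_0$, every $T>0$ and every $\kappa>0$,*
$$\liminf_{N\to\infty}I^{\rm av}(q_0)>0,\qquad\liminf_{N\to\infty}I^{\rm med}(q_0)>0,\qquad\lim_{N\to\infty}\Delta(q_0,\kappa)=1.$$
*In particular, for $1/2<\sigma\le2/3$ these statements hold for all $q_0$.*

In the paramagnet the statements hold because $R\to0$. Their content lies in the ordered phase.

It suffices to work along an arbitrary subsequence on which the disorder-averaged law of $|R|$ converges to a measure $\mu$. Let $q(x)$ be the right-continuous quantile function of $\mu$, extended by $1$ for $x\ge1$.

### A. Limiting overlap distribution

We first connect the cascade of Sec. III with the original Gibbs measure.

**Proposition.** *Let $1/2<\sigma<1$. Along the subsequence, $(|R_{ab}|)_{a\ne b}$ converges in law to $(q(\Lambda_{ab}))_{a\ne b}$. There are also integers $k_0(N)\to\infty$, with $k_0/V_N\to0$, for which the following holds. In the model $z_0$ with field increments of variance $1/N$ at each of $k_0$ levels,*
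$$\int\mathbb E_x\big(R-q(x)\big)^2dx\to0.\tag{10}$$

*Proof.* Fix $k$ and add increments of variance $1/N$ at each level. Take $B$ to be the ring. Equations (3) and (4) give $\Gamma(x_{l+1})-\Gamma(x_l)\ge\chi_l/2$ for $l<k-1$, so $\sum_l\chi_l\le3$. Lemma 2 with $t=k^{-1/3}$ gives, uniformly in $N$,
$$\int\mathbb E_x\big(R-\Gamma(x)\big)^2dx\le Ck^{-1/3}.\tag{11}$$

The model with fields has a standard representation [16] as a Gibbs measure proportional to $\pi_\gamma e^{-\beta\mathcal H+h_\gamma\cdot S}$. Here $\gamma$ is a leaf of a cascade with weights $\pi_\gamma$. Under this measure the branching levels of the replicas have the law of $\lfloor k\Lambda_{ab}\rfloor$. The field terms have covariance $(1+\gamma\wedge\gamma')R$.

We show that these fields do not change the limiting law of $(|R_{ab}|)$. Let $f$ be a continuous function of finitely many $|R_{ab}|$. We use two consequences of Gaussian interpolation:

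- Changing the covariance changes $\mathbb E\langle f\rangle$ by at most a constant times the mean absolute covariance difference along the interpolation.
- Adding or removing an independent term of bounded variance changes the mean of a nonnegative observable by at most a bounded factor. This follows from Gronwall's inequality.

The second fact lets us keep only the $n$ heaviest leaves, with an error that vanishes as $n\to\infty$, uniformly in $N$.

*Local changes do not matter.* This is the ergodicity argument of Newman and Stein [17]. Let $E$ be a fixed finite set of bonds, and let $|\varphi|\le1$. By translation invariance,
$$\operatorname{Cov}\big(\varphi(J_E),\langle f\rangle\big)=\operatorname{Cov}\Big(N^{-1}\sum_i\varphi(J_{E+i}),\langle f\rangle\Big)=O(N^{-1/2}),$$
uniformly in $\varphi$. The conditional mean $\mathbb E[\langle f\rangle|J_E]$ is uniformly Lipschitz, and $J_E$ has a positive density. Hence prescribing any value of $J_E$ changes $\mathbb E\langle f\rangle$ by $o(1)$.

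The total variance of the long bonds at a site is small. We may therefore delete all bonds at finitely many sites and insert any fixed finite set of bonds there. This holds both with and without the cascade fields.

*Local changes can imitate the fields.* Related reweighting arguments appear in Refs. [7,11]. Delete the bonds at sites $0,\dots,n$, and put $\iota_\gamma=(1-S_0S_\gamma)/2$ for $1\le\gamma\le n$. Take a fixed window $B$ disjoint from these sites, and fields $h_\gamma$ supported on $B$. Add to the exponent
$$-L\Big(\sum_\gamma\iota_\gamma-1\Big)^2+\sum_\gamma\iota_\gamma\big(\ln\pi_\gamma+S_0\,h_\gamma\cdot S\big).$$
Up to a constant, this is a sum of pair interactions at the chosen sites. As $L\to\infty$, summing over their spins gives a weight proportional to $\sum_\gamma\pi_\gamma\cosh(h_\gamma\cdot S)$. Since $f$ is even in every replica, $\cosh$ may be replaced by $\exp$. Such fields thus leave the limit of $\mathbb E\langle f\rangle$ unchanged, and we may average over them.

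Choose them Gaussian, with covariance $(1+\gamma\wedge\gamma')R_B$. Lemma 3 and the two interpolation facts let us replace $R_B$ by $R$, with an error that vanishes as $|B|\to\infty$ after $N\to\infty$. Restoring the deleted bonds proves the invariance.

By Eq. (11), $\mu$ is now within quadratic transport distance $Ck^{-1/6}+o(1)$ of the law of $\Gamma(\Lambda_{12})$. Both $q$ and $\Gamma$ are monotone, so $\|\Gamma-q\|\le Ck^{-1/6}+o(1)$. Letting $k\to\infty$ sufficiently slowly proves both assertions. ∎

### B. Weight near $q=0$

We prove that $\mu([0,q_0))>0$. Suppose instead that $q(0)\ge q_0$, and put $\delta(x)=q(x)-q(0)$. Then $\delta(x)\to0$ as $x\to0$. We may assume $\sigma\le0.7$, so that $\alpha\le0.4$.

Take a large power of two $M$. The limit $N\to\infty$ is always taken before $M\to\infty$. Use a grid with $k\ge N^2$ divisible by $k_0$. Define
$$\hat u(x_l)=q(x_l)+(l+1)/k^2.$$
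This path is positive and strictly increasing in $l$, and $\|\hat u-q\|\to0$.

#### 1. Optimized fields beyond the length $M$

Let $\lambda=\sum_{j\ge M}w_j\asymp\beta^2M^{-\alpha}$ and $U=(\lambda M)^{1/2}\asymp V_M^{1/2}$. Replace all windows with $|B|\ge M$ by fields. Use the trial $\hat u$ for half of each weight and a trial $u$ for the other half. Call the functional $\mathcal P(\hat u,u)$.

Apply the upper bound in Eq. (5) at $z_0$, using Lemma 3 and Eq. (10). Removing the weak fields of $z_0$ costs $o(1)$. Thus, for large $N$,
$$\mathcal P(\hat u,\hat u)\le F+C\lambda/U.$$

Minimize $\mathcal P(\hat u,u)$ over paths $u$. A minimum exists because the penalty is quadratic and $\psi$ is Lipschitz. Let $z_1$ be the minimizing model, $\mathcal P_1\le F+C\lambda/U$ its value, and $\Gamma$ its overlap path. Equation (6) forces the minimizer to be $u=\Gamma$.

If only the second half is replaced, the functional is at least $F$. Replacing the first half then adds at least $\lambda\|\Gamma-\hat u\|^2/8$, by Eq. (5). Therefore $e=\Gamma-q$ satisfies
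$$\|e\|^2\le C/U.\tag{12}$$

All field increments at $z_1$ are positive. By Eqs. (3) and (4), $\Gamma$ is positive and strictly increasing in $l$, so the minimum is interior. With $p_l=p(x_l)$, the second-order condition reads
$$\partial\Gamma(x_l)/\partial p_l\le2/\lambda.$$

To compute this derivative, write the mean under the untilted Gaussian law:
$$N\Gamma(x_l)=\mathbb E\Big[|m_l|^2\exp\Big(x_l\Phi_l-k^{-1}\sum_{j<l}\Phi_j\Big)\Big].$$
Increasing $p_l$ moves variance from step $l+1$ to step $l$. After subtracting the irrelevant constant $Np_{k-1}/2$ from every $\Phi_j$, we have
$$\partial_{p_l}\Phi_l=-\tfrac12\big(\operatorname{tr}H_l+x_{l+1}|m_l|^2\big),\qquad\partial_{p_l}\Phi_j=-\tfrac1{2k}\mathbb E\big[|m_l|^2\big|\mathcal F_j\big]\quad(j<l).$$
It follows that
$$\big(\partial_{p_l}+\tfrac12\nabla_h^2+x_lm_l\cdot\nabla_h\big)|m_l|^2=\operatorname{tr}H_l^2-\tfrac2km_l^{\mathsf T}H_lm_l,$$
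where $\nabla_h^2$ here denotes the Laplacian. The last term and the derivatives of the exponential weight contribute $O(N^2/k)$. Hence
$$\partial\Gamma(x_l)/\partial p_l=N^{-1}\mathbb E\operatorname{tr}H_l^2+O(N/k).$$
Translation invariance now gives, for every window and every level at $z_1$,
$$\chi_l\le\frac3{\lambda|B|}.\tag{13}$$

#### 2. Fluctuations at shorter lengths

At $z_1$, take a window of length $j=sM\le M$. Put $V=\lambda j=sU^2$ and $\mathcal W_j=\int W\,dx$. The function $\rho(x,t)=q(x+t)-q(x-t)$ satisfies $0\le\rho\le1$ and $\int\rho\,dx\le2t$. By Eqs. (7) and (13),
$$W(x)\le C\Big[\frac1{xtV}+\rho(x,t)^2+e(x+t)^2+e(x-t)^2\Big].$$

We integrate over a range $[X,2X]$ with $y=X\sqrt V\ge4$. At most two values of $t\le X/2$ are used in each range. The terms containing $e$ therefore sum to at most $C\|e\|^2$ over dyadic ranges. There are two bounds on the remaining terms.

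The choice $t=X/2$ gives
$$C\big[V^{-1/2}/y+X\delta(3X)^2\big].\tag{14}$$
Alternatively, put $t_\pm=y^{\pm1/8}V^{-1/2}$. Use $t_+$ where $\rho(x,t_+)\le y^{-5/8}$. The other points have measure at most $2t_+y^{5/8}$, and there we use $t_-$. This gives
$$C\Big[\frac1{t_+V}+Xy^{-5/4}+\frac{t_+y^{5/8}}{Xt_-V}+t_-\Big]\le CV^{-1/2}y^{-1/8}.\tag{15}$$

Fix $4\le Y\le Y'$ and put $x_*=Y/\sqrt V$. Use Eq. (14) for $Y\le y<Y'$ and Eq. (15) for $y\ge Y'$. For $x<x_*$, apply Eq. (8) with $x'=x+x_*$. If $2x_*\le1$, the result is
$$\mathcal W_j\le C\Big[\|e\|^2+\int_0^{2x_*}|e|\,dx+V^{-1/2}\Big(\frac1Y+Y'\delta\big(3Y'/\sqrt V\big)+Y'^{-1/8}\Big)\Big].\tag{16}$$

Define
$$A(Z)=U\int_0^{2Z/U}|e|\,dx.$$
Equation (12) gives $A(Z)\le C\sqrt Z$. Taking $Y=Y'=4$ in Eq. (16) shows that
$$U\mathcal W_j\le Cs^{-1/2}\tag{17}$$
for all $s\le1$. When $2x_*>1$, this follows instead from $W\le4$.

Now keep $s$ bounded away from zero and $Z\ge4s^{-1/2}$ bounded. Take $x_*=Z/U$, choose $Y'$ large, and then choose $M$ large. Since $\delta(x)\to0$, we obtain
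$$U\mathcal W_j\le C\Big[1+A(Z)+\frac1{sZ}\Big].\tag{18}$$
The constant does not depend on the bounds imposed on $s$ and $Z$. In particular, $Z=4s^{-2/3}$ gives
$$U\mathcal W_j\le Cs^{-1/3}.\tag{19}$$

#### 3. Upper bound on the cost of cutting the ring

Fix $0<\varepsilon\le1/16$. Hardy's inequality and Eq. (12) imply
$$\sum_{n\ge0}A(Z_n)^2/Z_n\le C,\qquad Z_n=4^n/\varepsilon.$$
There is consequently a constant $K_\varepsilon$, independent of $M$, $N$ and $T$, with the following property. Some $K=8^n\in[1/\varepsilon,K_\varepsilon]$ satisfies
$$A(Z)\le\varepsilon\sqrt Z,\qquad Z=K^{2/3}/\varepsilon .$$

Cut the ring into blocks of length $\ell=M/K$, with at most one shorter block. A fraction at most $\min(1,2j/\ell)$ of the windows of length $j$ crosses a cut. By Eq. (1), the crossing windows have mean load
$$\bar\lambda\asymp\lambda K^\alpha.$$

We estimate $\sum_{j<M}w_j\min(1,j/\ell)\mathcal W_j$. A dyadic range of $s$ has weight at most $C\lambda s^{-\alpha}\min(1,sK)$. In units of $C\lambda/U$, the contributions are as follows.

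- For $s\ge\varepsilon/K$, Eq. (18) with the chosen $Z$ gives $K^\alpha+(\varepsilon^{1/2}+\varepsilon^{1-\alpha})K^{\alpha+1/3}$.
- For $s_0\le s<\varepsilon/K$, Eq. (19) gives $\varepsilon^{2/3-\alpha}K^{\alpha+1/3}$.
- For $s<s_0$, Eq. (17) gives $Ks_0^{1/2-\alpha}$. This is at most one if $s_0$ is chosen small enough, depending on $K_\varepsilon$.

Since $K\ge1/\varepsilon$, the sum is at most $C\varepsilon^{1/6}K^{\alpha+1/3}\lambda/U$.

Let $\mathcal P_{\rm cut}(u)$ be the functional obtained from the original model by replacing every crossing window with the trial $u$. Put
$$\xi=c_*(\bar\lambda\ell)^{-1/2},\qquad\tilde u(x)=\hat u(\max\{x,\xi\}),$$
with $\xi$ rounded to the grid. The small constant $c_*$ will depend only on $q_0$. For large $M$ and then large $N$, Eq. (12) gives
$$\|\tilde u-\Gamma\|^2\le C/U+C\xi\delta(\xi)^2+o(1)\le C/U.$$

Starting at $z_1$, replace the remaining crossing windows and change both existing trials to $\tilde u$. Equations (5) and (6) bound the increase from $\mathcal P_1$ by the sum just estimated, plus $C\bar\lambda\|\tilde u-\Gamma\|^2$. Thus
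$$\mathcal P_{\rm cut}(\tilde u)-F\le C\varepsilon^{1/6}K^{\alpha+1/3}\,\lambda/U.\tag{20}$$

#### 4. Lower bound on the same cost

We adapt Lemma 8 of Ref. [9]. Since $\mathcal P_{\rm cut}(u)\ge F$ for every path, it suffices to find a trial that improves on $\tilde u$.

The blocks are now independent, and the shorter block contributes $o(1)$. Put $q_1=\hat u(\xi)\in[q_0,2]$. In a full block, let $G$ be $\Phi_l$ at the level $x_l=\xi$. We regard it as a function of the level-zero fields $\sqrt{\lambda_iq_1}\,\omega_i$. It is even in $\omega$, and
$$\partial_{\omega_i}G=\sqrt{\lambda_iq_1}\,m_i,\qquad|m_i|\le1.$$

Put $\Theta=q_1\sum_i\lambda_i=q_1\bar\lambda\ell+o(1)$. At fixed bonds, let $\Pi m_i$ be the projection of $m_i$ on linear functions of $\omega$. Let $r$ and $b$ be the $\lambda_i$-weighted averages of $\mathbb Em_i^2$ and $\mathbb E(m_i-\Pi m_i)^2$, respectively.

The nonconstant Hermite terms of $G$ have degree two or degree at least four. Therefore
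$$\mathbb E\operatorname{Var}_\omega G\le\Theta\,(r/2-b/4).\tag{21}$$
Each $\Pi m_i$ is Gaussian, whereas $m_i$ is bounded. Define $\phi(a)=\mathbb E(\sqrt a\,|\omega_1|-1)_+^2$, which is convex and increasing. Jensen's inequality gives $b\ge\phi(r-b)$. Hence $r\ge q_0/2$ implies
$$b\ge b_0:=\min\{q_0/4,\phi(q_0/4)\}>0.$$
Put $\eta_0=\min\{b_0/8,q_0/2\}$. There are two cases.

If $|r-q_1|>\eta_0$, take $u'=\bar\Gamma$ in Eq. (6). Since $\bar\Gamma=r+o(1)$ on $[0,\xi)$, this lowers the functional by at least $\bar\lambda\xi\eta_0^2/4-o(1)$.

If $|r-q_1|\le\eta_0$, let $u'=0$ on $[0,\xi)$ and $u'=\tilde u$ elsewhere. This moves the level-zero fields to the level $\xi$. The change in the functional is
$$\frac1\ell\,\mathbb E\Big[\frac1\xi\ln\mathbb E_\omega e^{\xi(G-\mathbb E_\omega G)}\Big]-\frac{\bar\lambda\xi q_1^2}4+o(1).$$
The function $G$ is $\sqrt\Theta$-Lipschitz. For $\xi\sqrt\Theta\le1$, Gaussian concentration and Taylor expansion bound the bracket by $\frac\xi2\operatorname{Var}_\omega G+C\xi^2\Theta^{3/2}$. By Eq. (21), the change is at most
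$$\bar\lambda\xi q_1\Big[\frac{r-q_1}4-\frac b8+C\xi\sqrt\Theta\Big]+o(1)\le-\frac{\bar\lambda\xi q_0b_0}{16}+o(1),$$
provided $c_*$ is small enough.

In both cases,
$$\mathcal P_{\rm cut}(\tilde u)-F\ge c(q_0)\sqrt{\bar\lambda/\ell}\ge c'(q_0)\,K^\sigma\lambda/U.\tag{22}$$

Equations (20) and (22) together require
$$c'(q_0)\le C\varepsilon^{1/6}K^{\sigma-2/3}.$$
For $\sigma\le2/3$, this fails when $\varepsilon$ is small. On $[2/3,0.7]$ the constants are uniform in $\sigma$ and independent of $T$. Fix $\varepsilon$ with $C\varepsilon^{1/6}<c'(q_0)/2$, and choose $\sigma_0\in(2/3,0.7]$ with $K_\varepsilon^{\sigma_0-2/3}\le2$. The inequality then fails for every $\sigma<\sigma_0$.

Hence $\mu([0,q_0))>0$. The subsequence was arbitrary, so $\liminf I^{\rm av}(q_0)>0$.

### C. Fraction of peaked samples and median cumulative distribution

Choose $0<x<\mu([0,q_0))$, so that $q(x)<q_0$. By the Proposition and spin-reversal symmetry, $P_{\mathcal J}$ converges in law to the symmetrized sample distribution of $q(\Lambda_{12})$.

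Let $\pi_1,\pi_2>0$ be the weights of the two largest classes at level $x$. By ultrametricity, all pairs with one replica in each class have the same value of $\Lambda_{12}<x$. The limiting measure therefore has an atom of mass at least $\pi_1\pi_2$ in $[-q(x),q(x)]$.

It follows that
$$\liminf_N\mathbb P\big(I_{\mathcal J}(q_0)>a\big)\ge\mathbb P(\pi_1\pi_2>a).$$
The right side exceeds $1/2$ for small $a>0$. This proves the assertion about the median.

For small $a$, consider the event that some open interval of length $a$, centered in $[-q(x),q(x)]$, has mass greater than $2\kappa a$. This event is open in the weak topology. Once the bin width is less than $a/2$, it forces a histogram value above $\kappa$ in $|q|<q_0$. Hence
$$\liminf_N\Delta(q_0,\kappa)\ge\mathbb P(\pi_1\pi_2>2\kappa a).$$
Letting $a\to0$ completes the proof of the Theorem. ∎

## VI. SUMMARY AND CONCLUSIONS

For $1/2<\sigma\le2/3$, zero belongs to the support of every limiting overlap distribution of the Gaussian long-range ring. Whenever this model is ordered, nearly orthogonal states coexist with positive weight. With probability tending to one, a sample has a sharp peak in any fixed neighborhood of zero overlap. The mean, the median and $\Delta$ thus all follow the RSB prediction. This range includes the exponent $\sigma=0.6$ of Ref. [3].

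Compared with Refs. [9,10], the result locates the lower edge of the overlap distribution and holds at every temperature. For each fixed $q_0$, it also reaches into the regime $\sigma>2/3$, where the critical behavior is not expected to be mean-field.

The argument of Sec. V C applies for all $\sigma<1$ whenever $q_0>\min\operatorname{supp}\mu$. For the arc distance at low temperature, Theorem 1 of Ref. [10] shows that $\mu$ is not a single atom. Along the subsequence, $\Delta$ then tends to one for some $q_0$ strictly below the top of the support, even at $\sigma=0.784$ and $0.896$.

We have not proved that the support reaches zero at those two exponents, and our $\sigma_0$ may approach $2/3$ as $q_0\to0$. We have not shown that $\mu$ has a density at zero. The proof uses Gaussian bonds between all pairs, so it does not cover the diluted rings or the short-range models simulated in Ref. [3].

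## References

[1] G. Parisi, Phys. Rev. Lett. **50**, 1946 (1983).

[2] D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986).

[3] M. Wittmann, B. Yucesoy, H. G. Katzgraber, J. Machta and A. P. Young, arXiv:1408.2482.

[4] B. Yucesoy, H. G. Katzgraber and J. Machta, Phys. Rev. Lett. **109**, 177204 (2012).

[5] A. A. Middleton, Phys. Rev. B **87**, 220201 (2013).

[6] A. Auffinger and W.-K. Chen, Probab. Theory Relat. Fields **161**, 817 (2015).

[7] P. M. Aronow and P. Lopatto, *Overlap structure of mixed even p-spin models*, arXiv:2609.17442.

[8] G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B **27**, 602 (1983).

[9] S. Franz, *Phase transitions in 1D spin glass models with power law interactions with and without a random field*, arXiv:2612.43423.

[10] S. Franz, G. Parisi and F. Ricci-Tersenghi, *Replica symmetry breaking in long-range spin glasses*, arXiv:2612.47081.

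[11] P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, *The local overlap law for the Edwards-Anderson model in high dimension*, arXiv:2612.47098.

[12] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976), Theorem 4.1.

[13] F. Guerra, Commun. Math. Phys. **233**, 1 (2003).

[14] P. M. Aronow and P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model*, arXiv:2609.09103.

[15] E. Bolthausen and A.-S. Sznitman, Commun. Math. Phys. **197**, 247 (1998).

[16] D. Panchenko, *The Sherrington-Kirkpatrick Model* (Springer, New York, 2013).

[17] C. M. Newman and D. L. Stein, Phys. Rev. Lett. **76**, 515 (1996).
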